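\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\l}{\lambda}
\newcommand{\g}{{\rm g}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\prtl}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Na}{\operatorname{Na}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title[Sharp bounds on restricted spectral clusters]{Sharp $L^q$ bounds on spectral clusters and their restrictions to submanifolds for low regularity metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal $L^q$ bounds on the restriction of a spectral cluster to a submanifold for metrics of class $C^{1,\alpha}$, $0\le\alpha<1$, where $\alpha=0$ stands for Lipschitz. The result holds in every dimension and codimension and for every $2\le q\le\infty$, with no logarithmic loss. This improves a theorem of Blair. In codimension zero it gives the full range of estimates for Lipschitz metrics left open by Koch, Smith and Tataru, including the critical exponent.
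\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M$ is a closed smooth manifold of dimension $n\ge2$ and $\g$ is a Riemannian metric on $M$ of class $C^{1,\alpha}$, which means Lipschitz if $\alpha=0$. The operator $\Delta_\g$, defined through its quadratic form, has discrete spectrum $\{-\l_j^2\}$. For $\l\ge1$ let $\Pi_\l$ be the orthogonal projection onto the eigenspaces with $\l_j\in[\l,\l+1]$. Elements of its range are called spectral clusters. Given a compact smooth embedded submanifold $P$ of dimension $1\le k\le n$, possibly $M$ itself, we ask for the smallest $\delta$ such that
\begin{equation}\label{main}
\|\Pi_\l f\|_{L^q(P)}\le C\l^\delta\|f\|_{L^2(M)}.
\end{equation}

For smooth metrics the answer is due to Sogge \cite{So} when $k=n$, and to Burq-G\'erard-Tzvetkov \cite{BGT} and Hu \cite{Hu} when $k<n$. Smith \cite{Sm1} and Blair \cite{Bl} extended these bounds to $C^{1,1}$ metrics. Below $C^{1,1}$, examples of Smith-Sogge \cite{SS1} and Smith-Tataru \cite{ST} show that clusters can concentrate in thinner tubes. Together with zonal harmonics, they force $\delta$ to be at least the larger of
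$$
\delta_1=\frac{n-1}2-\frac kq,\qquad \delta_2=\frac2{3+\alpha}\Big(\frac{n-1}2-\frac{k-1}q\Big).
$$
We have $\delta_1\ge\delta_2$ precisely when $q\ge q_c$, where
$$
q_c=\frac2{n-1}\Big(k+\frac2{1+\alpha}\Big).
$$

When $k=n$, Smith \cite{Sm2} proved \eqref{main} with $\delta=\delta_2$ for $q\le\frac{2(n+1)}{n-1}$, and with $\delta=\delta_1$ for $q=\infty$. The strongest results in between are those of Koch-Smith-Tataru \cite{KST} for Lipschitz metrics. For $n=2$ they obtain the optimal bound when $q>8$, and lose a power of $\log\l$ when $6<q\le8$. For $n\ge3$ they obtain it when $q>\frac{6n-2}{n-1}$, and leave the remaining range open. See \cite{CNS} for a recent account.

When $k<n$, Blair \cite[Theorem 1.1]{Bl} proved \eqref{main} with $\delta=\delta_2$ for $k=n-1$ and $q\le\frac{2n}{n-1}$. In all other cases his exponent is $\delta_1+\sigma/q$, where $\sigma=\frac{1-\alpha}{3+\alpha}$. It is subject to the admissibility condition $\delta_1+\sigma/q<1+\alpha$ (equality is allowed if $\alpha=0$), and there is an extra factor $(\log\l)^{1/2}$ when $(k,q)=(n-2,2)$.

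We show that the known examples give the correct answer in every case.

\begin{theorem}\label{thm:main}
Let $\g\in C^{1,\alpha}$ with $0\le\alpha<1$, and let $1\le k\le n$. Then for all $2\le q\le\infty$ and $\l\ge1$,
$$
\|\Pi_\l f\|_{L^q(P)}\le C\l^{\max(\delta_1,\delta_2)}\|f\|_{L^2(M)},
$$
with $C$ depending only on $M$, $\g$ and $P$.
\end{theorem}

Thus the loss $\sigma/q$ in \cite{Bl} disappears when $q\ge q_c$. This covers all $q$ if $k\le n-3$. The admissibility condition and the logarithm are also removed. For $k=n$ and $\alpha=0$ the theorem is the pair of estimates singled out in \cite{KST}, with critical exponent $\frac{2(n+2)}{n-1}$. Doubling a manifold with boundary produces a Lipschitz metric. Hence Dirichlet and Neumann clusters obey Sogge's bound for $q\ge\frac{2(n+2)}{n-1}$, which for $n\ge5$ extends the range $q\ge4$ of Smith-Sogge \cite{SS2}.

The proof begins with an estimate on the set where a normalized cluster exceeds $(\l\theta)^{(n-1)/2}$. As in \cite{KST}, we work on time intervals whose length depends on this height. The new point is that we also truncate the coefficients at the height dependent frequency $\l\theta$. The long time part of the kernel of the resulting propagator is then $O((\l\theta)^{n-1})$. It can be absorbed in a $TT^*$ argument of the kind used by Bourgain \cite{Bo} and Blair-Sogge \cite{BS}. This avoids the weak localization which limits the higher dimensional result of \cite{KST}.

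To reach $q=q_c$ we must sum over $\theta$ without loss. A pointwise decomposition in the spirit of Bourgain-Guth \cite{BG} reduces matters to two waves meeting at angle $\theta$, and a count of transverse tubes gives a gain for such pairs. The sum over $\theta$ converges because a frequency distribution of mass one can split into heavy pieces only a limited number of times. A related summation, with the angle measured from a fixed boundary, appears in \cite{SS2}. Codimension three and higher is handled by the multiplier of Morawetz \cite{Mo}.

\subsection*{Notation}
We write $\|\cdot\|$ for $L^2$ norms and $D=-i\prtl$. The operator $S_r$ smoothly truncates the $x$-frequencies to $|\xi|\le2r$, and is the identity on $|\xi|\le r$. We fix an integer $N$, large in terms of $n$ and $\alpha$, and set $\omega_r(y)=r^j(1+r|y|)^{-2N}$ for $y\in\RR^j$. The center of a cube $Q$ in frequency space is $\xi_Q$, and $CQ$ is its concentric dilate. Constants implicit in $\lesssim$ are independent of $\l$ and of all scales introduced below.

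\subsection*{Remark on optimality}
A normalized zonal harmonic on the sphere has size $\l^{(n-1)/2}$ on a ball of radius $\approx\l^{-1}$. This gives $\delta\ge\delta_1$ if the pole lies on $P$. The normalized clusters of \cite{SS1,ST} have size $\l^{(n-1)/(3+\alpha)}$ on a tube of length one and radius $\approx\l^{-2/(3+\alpha)}$. This gives $\delta\ge\delta_2$ if $P$ contains the axis, as noted in \cite{Bl} for $k=n-1$. So Theorem \ref{thm:main} cannot be improved for any $n,k,q,\alpha$.

\subsection*{Remark on the hypotheses}
The theorem does not extend to $\alpha=1$: Wang-Zhang \cite{WZ} show that for $(k,q)=(n-2,2)$ the logarithm cannot then be dropped, even for smooth metrics. We make no curvature assumption on $P$, and do not address the curved case of \cite[Theorem 1.2]{Bl}.

\section{Microlocal reductions}\label{sec:red}

We may assume that $\l$ is large. Set
$$
d=n-1,\qquad m=n-k,\qquad \gamma=\frac{1-\alpha}{1+\alpha},\qquad p=2+\gamma-m,\qquad \theta_0=\l^{-\frac1{2+\gamma}}.
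$$
Then $q_c=2+2p/d$, which exceeds $2$ exactly when $m\le2$. Also $\l^{\delta_2}=(\l\theta_0)^{m/2}$ at $q=2$, and $q\delta_1=q\delta_2=1+\gamma$ at $q=q_c$. By H\"older's inequality it suffices to treat $q=2$, $q=\infty$ and, when $m\le2$, $q=q_c$.

Let $f$ be a cluster with $\|f\|=1$. Write $f=e^{\l^{-2}\Delta_\g}\tilde f$, where $\tilde f$ is a cluster of comparable norm. For $0<t\le1$ the kernel of $e^{t\Delta_\g}$ is bounded by $Ct^{-n/2}e^{-c\dist(x,y)^2/t}$, by Saloff-Coste \cite{SC}. This device is used in \cite{Sm2,Bl} for $q=\infty$; we use it for all $q$.

Take a fine partition of unity, subordinate near $P$ to charts in which $P=\RR^k\times\{0\}$. After a linear change of variables and a dilation, we may extend $\g$ to $\RR^n$ with $\|\g^{ij}-\delta^{ij}\|_{C^{1,\alpha}}\le c_0$, where $c_0$ is as small as we wish. By elliptic regularity, each piece $w$ of $\tilde f$ satisfies
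\begin{equation}\label{quasi}
\|w\|+\l^{-1}\|\nabla w\|+\l^{-2}\|\nabla^2w\|+\l^{-1}\|\g^{ij}\prtl_i\prtl_jw+\l^2w\|\lesssim1 .
\end{equation}
The Gaussian bound shows that it suffices to prove
\begin{equation}\label{goal}
\big\|\,\omega_\l*|w|\,\big\|_{L^q(P_0)}\lesssim\l^{\max(\delta_1,\delta_2)},
\end{equation}
where $P_0$ is a ball of diameter one in $\RR^k\times\{0\}$.

We need only a first order calculus. Let $c(x,\zeta)$ be Lipschitz in $x$, and smooth and compactly supported in $\zeta$. Writing $c=\int\check c(x,y)e^{iy\cdot\zeta}dy$, its Weyl quantization is
\begin{equation}\label{weyl}
c^w(x,D/\l)f(x)=\int\check c\big(x+\tfrac y{2\l},y\big)f\big(x+\tfrac y\l\big)\,dy .
\end{equation}
The standard quantization has $\check c(x,y)$ in the integrand instead. These formulas show that such operators are bounded on $L^2$. They also show that, modulo $O(\l^{-1})$, the two quantizations agree and composition corresponds to multiplication of symbols.

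Write $w=w_0+\sum_{i\ge1} w_i$ with $w_i=\chi_i(D/\l)w$. Here the finitely many $\chi_i$ have small supports and sum to one near the unit sphere. Since $\g$ is Lipschitz, each term satisfies \eqref{quasi}. For $c_0$ small, Plancherel's theorem gives $\|w_0\|\lesssim\l^{-1}$. By Cauchy-Schwarz,
$$
\|\omega_\l*|w_0|\|_{L^q(P_0)}\lesssim\l^{\frac n2-\frac kq}\|w_0\|\lesssim\l^{\delta_1-\frac12}.
$$
So high frequencies impose no admissibility condition.

For the other terms, Minkowski's inequality reduces \eqref{goal} to a uniform bound on the $L^q$ norm of $w_i$ over translates of $P_0$. Choose a coordinate $t$ whose dual variable $\zeta_t$ does not vanish on the support of $\chi_i$. Call the other coordinates $x\in\RR^d$, with dual variables $\eta$. Near that support, $\g^{ij}\zeta_i\zeta_j-1$ is a nonvanishing multiple of $\zeta_t-r(t,x,\eta)$ with $r$ real. The calculus gives
$$
\|(D_t-\l r(t,x,D_x/\l))w_i\|\lesssim1 ,
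$$
and the energy estimate yields $\sup_t\|w_i(t)\|\lesssim1$. Bernstein's inequality in $x$ now settles $q=\infty$. If $t$ can be taken normal to $P$, it also gives the bound $\l^{\delta_1}$ for every $q$. The case $q=2$, $m\ge3$ of \eqref{goal} is proved directly in \S\ref{sec:high}. Until then we assume $m\le2$.

After a rotation of $\RR^k$, each remaining $\chi_i$ is supported in $|\zeta-e_1|\le\veps$, and we take $t=x_1$. Then $P=\RR\times\Sigma$, where
$$
\Sigma=\{x''=0\},\qquad x=(x',x'')\in\RR^{k-1}\times\RR^m.
$$
Let $b$ be the product of $1-r-|\eta|^2/2$ with a cutoff to $|\eta|\le2\veps$ which equals one for $|\eta|\le\veps$. Choosing $\veps$ and then $c_0$ small, we have
\begin{equation}\label{bhyp}
\|\prtl_\eta^\beta b\|_{C^{1,\alpha}_x}\le C_\beta,\qquad
|\prtl_\eta^2b|+|\prtl_x\prtl_\eta b|+\|\prtl_xb\|_{C^\alpha_x}\le\veps_0,
\end{equation}
where $\veps_0$ is a small dimensional constant and $C^0$ means $L^\infty$. Put
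$$
a(t,x,\xi)=\frac{|\xi|^2}{2\l}+\l b(t,x,\xi/\l),\qquad \LL=D_t+a^w(t,x,D).
$$
Then $\|\LL(e^{-i\l t}w_i)\|\lesssim1$. The conditions \eqref{bhyp} are translation invariant. Fix $\chi\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$, and let $\chi_0(\xi)=\prod_i\chi(\xi_i)$. By Duhamel's formula it suffices to prove the following.

\begin{theorem}\label{thm:model}
Let $m\le2$, and suppose $\LL u=0$ and $\|u(t)\|=1$ for $t\in[0,1]$. Then
\begin{align}
\|\chi_0(D/\l)u\|_{L^2([0,1]\times\Sigma)}^2&\lesssim(\l\theta_0)^m,\label{L2}\\
\|\chi_0(D/\l)u\|_{L^{q_c}([0,1]\times\Sigma)}^{q_c}&\lesssim\l^{1+\gamma}.\label{Lqc}
\end{align}
\end{theorem}

\section{Level set estimates}\label{sec:level}

To an angle $\phi$ we attach two times, a length and a height:
$$
T_\phi=\phi^\gamma,\qquad \tau_\phi=(\l\phi^2)^{-1},\qquad \ell_\phi=\phi T_\phi,\qquad H_\phi=(\l\phi)^{d/2}.
$$
If $\phi\ge\theta_0$ then $\tau_\phi\le T_\phi$ and $\ell_\phi^{-1}\le\l\phi$, with equality at $\theta_0$. Note also that
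\begin{equation}\label{ell}
\ell_\phi^{1+\alpha}=\phi^2,\qquad \ell_\phi^\alpha=\phi/T_\phi,\qquad \ell_\phi^{\alpha-1}=T_\phi^{-2}.
\end{equation}

Fix $\phi\in[\theta_0,1]$. Define $a_1$ and $a_0$ by replacing $b$ in $a$ with $S_{\l\phi}b$ and $S_{1/\ell_\phi}b$ respectively. Let $\LL_\phi=D_t+a_1^w$, and let $\UU_\phi(t,s)$ be its unitary propagator. Let $\Phi_{t,s}$ be the Hamiltonian flow of the smoother symbol $a_0$. By \eqref{weyl},
\begin{equation}\label{trunc}
\|\LL-\LL_\phi\|_{L^2\to L^2}\lesssim\l(\l\phi)^{-1-\alpha}=T_\phi^{-1}(\theta_0/\phi)^{\alpha(2+\gamma)}\le T_\phi^{-1}.
\end{equation}

Given $\tau\in[\l^{-1},T_\phi]$, put $\vartheta=\max(\phi,(\l\tau)^{-1/2})$. The \emph{$(\phi,\tau)$-units} are $\tau$ for time, $\tau\vartheta$ for $x$, and $\l\vartheta$ for $\xi$. By \eqref{bhyp} and \eqref{ell}, $|\prtl_x^2a_0|\lesssim\veps_0\l T_\phi^{-2}$. Hence in these units the difference $\Delta z=(\Delta x,\Delta\xi)$ of two trajectories satisfies
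\begin{equation}\label{flow}
\prtl_t\Delta x=\Delta\xi+O(\veps_0|\Delta z|),\qquad \prtl_t\Delta\xi=O(\veps_0|\Delta z|).
\end{equation}
In particular $\Phi_{t,s}$ is uniformly bi-Lipschitz for $|t-s|\le\tau$.

Let $\varphi$ be a product of real, even Schwartz functions of one variable with Fourier support in $[-1,1]$. We normalize it so that
$$
W_\rho f(x,\xi)=\rho^{d/2}\int e^{-i\xi\cdot(y-x)}\varphi(\rho(y-x))f(y)\,dy
$$
is an isometry from $L^2(\RR^d)$ into $L^2(\RR^{2d})$. For $Y\subset\RR^{2d}$ put
$$
\|F\|_Y=\|(1+\dist(\cdot,Y))^{-N}F\|,
$$
with the distance taken in $(\phi,\tau)$-units. The next lemma adapts a commutator argument familiar from the $C^2$ theory (cf.\ \cite{KT}).

\begin{lemma}\label{lem:prop}
Let $|t-s|\le\tau$ and $W=W_\rho$, where $(\tau\vartheta)^{-1}\le\rho\le\l\vartheta$. If $V,\bar V$ are unit cubes in phase space with centers $z,\bar z$, then for every $l$
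\begin{equation}\label{block}
\|1_{\bar V}W\UU_\phi(t,s)W^*1_V\|_{L^2\to L^2}\lesssim_l(1+|\bar z-\Phi_{t,s}z|)^{-l}.
\end{equation}
Consequently, for every $Y$,
\begin{equation}\label{weighted}
\|W\UU_\phi(t,s)W^*F\|_Y\lesssim\|F\|_{\Phi_{s,t}Y}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z(r)=(x(r),\xi(r))=\Phi_{r,s}z$. In the original units, set
$$
X=\frac{x-x(r)}{\tau\vartheta},\qquad \Xi=\frac{D-\xi(r)}{\l\vartheta}.
$$
Let $\mathcal N_r(f)$ be the sum of the norms of all products of at most $l$ components of $X,\Xi$ applied to $f$.

Applying $X$ or $\Xi$ to $W^*F$ amounts to multiplying $F$ by the corresponding symbol. The error is a transform of the same kind with another Schwartz window, times $(\rho\tau\vartheta)^{-1}\le1$ or $\rho/\l\vartheta\le1$. All such transforms are bounded on $L^2$. Iterating this statement and its adjoint gives
$$
\mathcal N_s(W^*1_VF)\lesssim\|F\|,\qquad \|(1+|\cdot-z(t)|)^lWf\|\lesssim\mathcal N_t(f).
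$$
So \eqref{block} follows once we show that $\mathcal N_t(\UU_\phi(t,s)f)\lesssim\mathcal N_s(f)$.

Let $\mathcal S$ be the class of symbols with $|\prtl_x^\mu\prtl_\xi^\nu c|\lesssim(\l\vartheta)^{|\mu|-|\nu|}$. Their Weyl quantizations are bounded on $L^2$, by the Calder\'on-Vaillancourt theorem. Since $\l\tau\vartheta^2\ge1$, commutation with $X$ or $\Xi$ preserves $\mathrm{Op}\,\mathcal S$. Both $a_0$ and $a_1$ have $x$-frequencies $\lesssim\l\vartheta$, so \eqref{bhyp} and \eqref{ell} give
\begin{gather*}
\prtl_\xi(a_1-a_0)\in\phi^2\mathcal S,\qquad \prtl_x(a_1-a_0)\in\l\phi T_\phi^{-1}\mathcal S,\\
\prtl_\xi^2a_0\in\l^{-1}\mathcal S,\qquad \prtl_x\prtl_\xi a_0\in\mathcal S,\qquad \prtl_x^2a_0\in\l T_\phi^{-2}\mathcal S.
\end{gather*}
We have the exact identities
$$
i[\LL_\phi,X]=\frac{(\prtl_\xi a_1)^w-\prtl_\xi a_0(r,z(r))}{\tau\vartheta},\qquad
i[\LL_\phi,\Xi]=-\frac{(\prtl_xa_1)^w-\prtl_xa_0(r,z(r))}{\l\vartheta}.
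$$
Write $a_1=a_0+(a_1-a_0)$, and apply Taylor's formula to the derivatives of $a_0$ at $z(r)$. Since $\phi\le\vartheta$ and $\tau\le T_\phi\le1$, each commutator takes the form
$$
\tau^{-1}(A_0+A_1X+A_2\Xi),\qquad A_i\in\mathrm{Op}\,\mathcal S.
$$
If $\LL_\phi v=0$, it follows that $\LL_\phi$ applied to any of the products defining $\mathcal N_r(v)$ has norm $\lesssim\tau^{-1}\mathcal N_r(v)$. The energy estimate and Gronwall's inequality now give \eqref{block}. Schur's test over a tiling by unit cubes then gives \eqref{weighted}.
\end{proof}

\begin{lemma}\label{lem:disp}
Let $\tau=|t-s|\in[\l^{-1},T_\phi]$ and $0\le j\le d$. Let $\Sigma_1,\Sigma_2$ be translates of $\RR^j\times\{0\}$, and let $\tr_i$ denote restriction to $\Sigma_i$. Then
$$
\|\tr_1\UU_\phi(t,s)\tr_2^*\|_{L^2(\Sigma_2)\to L^2(\Sigma_1)}\lesssim(\l\vartheta)^{d-j}.
$$
In particular, taking $j=0$, the kernel of $\UU_\phi(t,s)$ is $O((\l\vartheta)^d)$.
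\end{lemma}

\begin{proof}
Take $W=W_{\l\vartheta}$, and let $W'$ be the corresponding transform on $\RR^j$. Tile phase space by unit cubes $V=V'\times V''$, split into tangential and normal variables, with centers $z_V=(x_V,\xi_V)$. Since $\varphi$ is a product,
$$
\|1_VW\tr_i^*F\|\lesssim(\l\vartheta)^{\frac{d-j}2}(1+\dist(x_V,\Sigma_i))^{-N}\|1_{V'}W'F\|.
$$
By \eqref{block} and Schur's test, it suffices to bound the sum of
$$
(1+\dist(x_V,\Sigma_2))^{-N}(1+|z_{\bar V}-\Phi_{t,s}z_V|)^{-N}(1+\dist(x_{\bar V},\Sigma_1))^{-N}
$$
over $V''$ and $\bar V$ with $V'$ fixed, and the symmetric sum. Summing in $\bar V$ leaves rapid decay in the distance from the position of $\Phi_{t,s}z_V$ to $\Sigma_1$. Since $|t-s|=\tau$, \eqref{flow} shows that the normal component of this position is a bi-Lipschitz function of the normal component of $\xi_V$. So the sum over the latter is bounded. The first factor controls the remaining sum. The symmetric sum is treated by reversing the flow.
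\end{proof}

For an interval $J$, put $\|v\|_J=\sup_J\|v(t)\|+\int_J\|\LL v(t)\|\,dt$.

\begin{proposition}\label{prop:lin}
Let $\theta\in[\theta_0,1]$, $0<\phi\le\theta$ and $|J|\ge\max(T_\phi,T_{\theta_0})$. Let $\chi_t(\xi)$ be a measurable family of Fourier transforms of measures of mass $O(1)$. Assume that on the support of $\chi_t$, the variable $\xi''$ lies in a ball of radius $O(\l\theta)$, which may depend on $t$. Put
$$
\mathcal A=|J|\,\l^{m-1}\phi^{-p}\log(2\theta/\phi).
$$
The following hold for $\Sigma$ and its translates.
\begin{enumerate}
\item[(a)] If $\phi\ge\theta_0$ and $E\subset J$ is measurable, then
$$
\int_E\|\chi_t(D)v(t)\|^2_{L^2(\Sigma)}\,dt\lesssim\big(\mathcal A+(\l\phi)^m|E|\big)\|v\|_J^2 .
$$
If $m\le1$, the logarithm in $\mathcal A$ may be omitted here.
\item[(b)] If $H\ge CH_\phi\|v\|_J$ with $C$ large enough, then
$$
H^2\big|\{(t,x)\in J\times\Sigma:\ \omega_{\l\theta}*|\chi_t(D)v(t)|(x)>H\}\big|\lesssim\mathcal A\|v\|_J^2.
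$$
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\phi\ge\theta_0$. Split $J$ into $O(|J|/T_\phi)$ intervals $J_1$ of length at most $T_\phi$. On each of them, \eqref{trunc} gives $\int_{J_1}\|\LL_\phi v\|\lesssim\|v\|_J$. So $v$ is a superposition of solutions of $\LL_\phi v=0$, cut off in time, of total norm $O(\|v\|_J)$.

For such solutions we use $TT^*$, which leads to the operators $\chi_t(D)\UU_\phi(t,s)\chi_s(D)^*$. Let $\tau=|t-s|$, and note that the multipliers are averages of translations.
\begin{itemize}
\item If $\tau\le\tau_\theta$, the norm on $L^2(\Sigma)$ is $O((\l\theta)^m)$, by Bernstein's inequality.
\item If $\tau_\theta\le\tau\le\tau_\phi$, that norm is $O((\l/\tau)^{m/2})$, by Lemma \ref{lem:disp}.
\item If $\tau_\phi\le\tau\le T_\phi$, that norm is $O((\l\phi)^m)$ and the kernel is $O(H_\phi^2)$, by the same lemma.
\end{itemize}
The integral of the first two bounds over $\tau\le\tau_\phi$ is at most a multiple of
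$$
\mathcal A_1=\tau_\phi(\l\phi)^m\log(2\theta/\phi)=\mathcal A\,T_\phi/|J|,
$$
with no logarithm if $m\le1$. Schur's test in $t,s$ and summation over $J_1$ give (a).

For (b), let $E\subset J_1\times\Sigma$ have finite measure. Use the $L^2$ bound for $\tau\le\tau_\phi$ and the kernel bound for $\tau>\tau_\phi$, and test on functions dominated by $1_E$. This gives
$$
\int_E|\chi_t(D)v|\lesssim\big((\mathcal A_1|E|)^{1/2}+H_\phi|E|\big)\|v\|_J .
$$
The same holds on translates of $\Sigma$, and hence with $\omega_{\l\theta}*|\chi_t(D)v|$ on the left. If $E$ lies in the level set, the left side is at least $H|E|$ and the term $H_\phi|E|$ is absorbed. Thus $H^2|E|\lesssim\mathcal A_1\|v\|_J^2$, and we sum over $J_1$.

Finally, $\l^{m-1}\theta_0^{-p}=(\l\theta_0)^m$, and $\mathcal A$ decreases in $\phi$. So for $\phi<\theta_0$, part (b) follows from part (a) at $\theta_0$ and the inequalities of Minkowski and Chebyshev.
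\end{proof}

Taking $\theta=1$ and $\phi=\theta_0$ in (a) proves \eqref{L2} when $m\le1$.

\section{Transverse interactions}\label{sec:trans}

Call $\theta\in[\theta_0,1]$ \emph{dyadic} if $\l\theta$ is a power of two. For the dyadic cubes $Q\subset\RR^j$ of side $\l\theta$, take a smooth partition of unity $\chi_Q$, adapted to $Q$ and supported in $2Q$. Put
$$
M_Qf=\omega_{\l\theta}*|\chi_Q(D)f|,\qquad\text{so that}\qquad M_Qf\lesssim(\l\theta)^{j/2}\|\chi_Q(D)f\|.
$$
Let $A$ be a large dimensional constant. For cubes of side $\l\theta$, write $Q\sim\bar Q$ if $A\l\theta\le|\xi_Q-\xi_{\bar Q}|\le18A\l\theta$. Set
$$
\Br_\theta f=\sup_{Q\sim\bar Q}\min(M_Qf,M_{\bar Q}f),\qquad \Na f=\sup_QM_Qf,
$$
where the last supremum is over the cubes belonging to the smallest dyadic $\theta$.

\begin{lemma}\label{lem:broad}
Pointwise on $\RR^j$, we have $|\chi_0(D/\l)f|\lesssim\Na f+\sum_{\theta\text{ dyadic}}\Br_\theta f$.
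\end{lemma}

\begin{proof}
Fix $x$, and list the values of $\l\theta$ in decreasing order as $r_0,r_1,\dots$. Let $\zeta$ be a bump function equal to one on $|\xi|\le2$ and supported in $|\xi|\le4$. Put $\mathfrak m_0=\chi_0(\xi/\l)$.

Given $\mathfrak m_i$, consider the cubes $Q$ of side $r_{i+1}$ for which $2Q$ meets the support of $\mathfrak m_i$. Let $\bar Q$ be one which maximizes $M_Qf(x)$, and set
$$
\mathfrak m_{i+1}(\xi)=\mathfrak m_i(\xi)\,\zeta\big((\xi-\xi_{\bar Q})/Ar_{i+1}\big).
$$
Each $\mathfrak m_i$ is supported in a ball of radius $4Ar_i$. Since the scales are geometric, $|\prtl^\beta\mathfrak m_i|\lesssim r_i^{-|\beta|}$ uniformly in $i$. So the kernel of $\mathfrak m_i(D)$ is $O(\omega_{r_i})$.

There are $O(1)$ cubes $Q$ of side $r_{i+1}$ with $(\mathfrak m_i-\mathfrak m_{i+1})\chi_Q\ne0$. Each satisfies $Q\sim\bar Q$ and $M_Qf(x)\le M_{\bar Q}f(x)$. Hence $|(\mathfrak m_i-\mathfrak m_{i+1})(D)f(x)|\lesssim\Br_\theta f(x)$, where $\l\theta=r_{i+1}$. The last multiplier contributes $O(\Na f(x))$. Summing the telescoping series proves the lemma.
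\end{proof}

We now localize the two waves in $\Br_\theta u$ to tubes. Fix a dyadic $\theta$ and a large power of four $R$ with $\psi=\theta/R\ge\theta_0$. Put $K=R^{1/2}$. From now on $W=W_{\l\theta_0}$, and phase space distances and speeds are measured in $(\psi,T_\psi)$-units. Lemma \ref{lem:prop} applies to this $W$, and a cube of side $\l\theta$ now has side $R$. Measures of sets, such as $|I|$, remain in the original units.

If $Q$ has side $\l\theta$, then $\chi_Q(D)f(y)=\langle Wf,Wk_y\rangle$, where $k_y$ is a bump of norm $O(H_\theta)$ at scale $(\l\theta)^{-1}$ about $y$. The function $Wk_y$ is supported in $\xi\in4Q$. It decays rapidly in $L^2$ beyond the distance $(\l\theta_0)^{-1}\le\ell_\psi$ from $y$. Averaging in $y$ gives
\begin{equation}\label{point}
M_Qf(x)\lesssim H_\theta\|Wf\|_{\{x\}\times4Q}.
\end{equation}

Partition $[0,1]$ into intervals $I$ with $T_\psi/2\le|I|\le T_\psi$. Fix one of them, with left endpoint $t_I$. For $\zeta\in\RR^{2d}$ write $\zeta(t)=(x_\zeta(t),\xi_\zeta(t))=\Phi_{t,t_I}\zeta$. Put
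$$
G_\psi=\LL_\psi u,\qquad \tilde u(t)=W\UU_\psi(t_I,t)u(t),\qquad \tilde G(t)=W\UU_\psi(t_I,t)G_\psi(t).
$$
Then $D_t\tilde u=\tilde G$, and $T_\psi\|G_\psi(t)\|\lesssim1$ by \eqref{trunc}. For $\Omega\subset\RR^{2d}$ define
$$
\nu(\Omega)=\|1_\Omega\tilde u(t_I)\|^2+|I|\int_I\|1_\Omega\tilde G\|^2dt,\qquad u_\Omega(t)=\UU_\psi(t,t_I)W^*1_\Omega\tilde u(t).
$$
Thus $\nu$ is a measure of mass $O(1)$. Using \eqref{trunc} again,
\begin{equation}\label{nu}
\|u_\Omega\|_I^2\lesssim\nu(\Omega).
\end{equation}

Suppose we are given $t\in I$, $x\in\RR^d$ and cubes $Q\sim\bar Q$ of side $\l\theta$. Let $z,\bar z$ be the points of $R\mathbb Z^{2d}$ nearest to $\Phi_{t_I,t}(x,\xi_Q)$ and $\Phi_{t_I,t}(x,\xi_{\bar Q})$. Let $e$ be the unit vector in the direction of $\xi_Q-\xi_{\bar Q}$. We call $\pi=(z,\bar z,e)$ the \emph{pair} determined by these data. Each lattice point occurs in $O(1)$ pairs. Let $B,\bar B$ be the balls of radius $C_1R$ about $z,\bar z$, where $C_1$ is a large dimensional constant.

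Let $\zeta\in B$ and $\bar\zeta\in\bar B$. At time $t$ their trajectories differ by $(0,\xi_Q-\xi_{\bar Q})+O(C_1R)$. If $A\gg C_1$ and $\veps_0$ is small, \eqref{flow} shows that throughout $I$
\begin{equation}\label{transv}
\tfrac12AR\le|\xi_\zeta-\xi_{\bar\zeta}|\le20AR,\qquad \prtl_t\,e\cdot(x_\zeta-x_{\bar\zeta})\ge\tfrac12AR .
\end{equation}

Split $I$ into $K$ equal intervals $J$. The \emph{cells} of $\pi$ are the moving slabs
$$
\Gamma=\{(t,x):\ t\in J,\ lK\le e\cdot(x-x_z(t))<(l+1)K\},\qquad l\in\mathbb Z.
$$
Let $\Omega_\Gamma$ be the set of $\zeta\in B$ such that $|e\cdot(x_\zeta(t)-x_z(t))-lK|\le2K$ for some $t\in J$. Define $\bar\Omega_\Gamma$ by the same condition with $\zeta\in\bar B$. Put
$$
\nu_\Gamma=\min(\nu(\Omega_\Gamma),\nu(\bar\Omega_\Gamma)),\qquad \nu_\pi=\min(\nu(B),\nu(\bar B)).
$$

\begin{lemma}\label{lem:cells}
For each pair $\pi$,
\begin{equation}\label{kakeya}
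\sum_\Gamma\nu_\Gamma\lesssim K\nu_\pi,\qquad \sum_\Gamma\nu_\Gamma^2\lesssim\nu(B)\nu(\bar B)\lesssim\nu_\pi .
\end{equation}
Moreover, suppose that $t,x,Q,\bar Q$ determine $\pi$, and let $\Gamma$ be the cell containing $(t,x)$. Put $Y=\{y:|y-x|\le dR,\ e\cdot(y-x)=0\}\times4Q$. Then
\begin{equation}\label{tail}
\|W(u-u_{\Omega_\Gamma})(t)\|_Y\lesssim R^{-N/4}\veps_z(t),\qquad\text{where}\quad\sum_z\veps_z(t)^2\lesssim1 .
\end{equation}
The same holds with $\bar Q,\bar\Omega_\Gamma,\bar z$ in place of $Q,\Omega_\Gamma,z$.
\end{lemma}

\begin{proof}
Trajectories from $B\cup\bar B$ have speed $O(R)$ relative to $z$, so they move by $O(K)$ relative to $z$ during each $J$. Hence a point lies in $O(1)$ of the sets $\Omega_\Gamma$ or $\bar\Omega_\Gamma$ for each $J$. This gives the first bound.

If $(\zeta,\bar\zeta)\in\Omega_\Gamma\times\bar\Omega_\Gamma$, then $|e\cdot(x_\zeta-x_{\bar\zeta})|\lesssim K$ on $J$. By \eqref{transv} this is possible for only $O(1)$ intervals $J$. So the sets $\Omega_\Gamma\times\bar\Omega_\Gamma$ have bounded overlap in $B\times\bar B$, which gives the second bound.

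For $C_1$ large, $\Phi_{t_I,t}$ maps the $K$-neighborhood of $Y$ into $\Omega_\Gamma$. Outside $\Omega_\Gamma$, the distance to $\Phi_{t_I,t}Y$ is therefore $\gtrsim R^{1/2}$, and it is also at least $|\zeta-z|-C_1R$. Now apply \eqref{weighted} to $F=(1-1_{\Omega_\Gamma})\tilde u(t)$. This gives \eqref{tail} with $\veps_z(t)=\|(1+|\cdot-z|/R)^{-N/2}\tilde u(t)\|$.
\end{proof}

\section{The critical exponent}\label{sec:crit}

Here we prove \eqref{Lqc}, assuming \eqref{L2}. The remaining case $m=2$ of \eqref{L2} is proved in \S\ref{sec:high}, independently of this section. All level sets are taken in $[0,1]\times\Sigma$.

\begin{proposition}\label{prop:broad}
There are $\veps,\kappa_0>0$ such that for $0<\kappa\le\kappa_0$,
$$
\sum_{\theta}(\kappa H_\theta)^{q_c}\big|\{\Br_\theta u>\kappa H_\theta\}\big|\lesssim\kappa^\veps\l^{1+\gamma},
$$
where the sum is over dyadic $\theta$ with $(\theta_0/\theta)^d\le\kappa$.
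\end{proposition}

We first check that this implies \eqref{Lqc}. Put $F=|\chi_0(D/\l)u|$. By \eqref{L2}, the set where $F\lesssim H_{\theta_0}$ contributes
$$
O\big(H_{\theta_0}^{q_c-2}(\l\theta_0)^m\big)=O\big((\l\theta_0)^{2+\gamma}\big)=O(\l^{1+\gamma}).
$$
Now let $\theta_1\ge C_*\theta_0$ be dyadic, with $C_*$ large. In Lemma \ref{lem:broad}, the term $\Na u$ and the terms with $\theta<\theta_1$ total $O(H_{\theta_1})$. Fix $0<\veps_1\le\frac12$. If $F>CH_{\theta_1}$ with $C$ large, then for some $i\ge0$ and $\theta=2^i\theta_1$,
$$
\Br_\theta u>\kappa_02^{-i\veps_1}H_{\theta_1}=\kappa_iH_\theta,\qquad \kappa_i=\kappa_02^{-i(\veps_1+d/2)}.
$$
We have $(\theta_0/\theta)^d\le\kappa_i$ provided $C_*^{-d}\le\kappa_0$. Therefore
$$
\sum_{\theta_1}H_{\theta_1}^{q_c}\,|\{F>CH_{\theta_1}\}|\lesssim\l^{1+\gamma}\sum_{i\ge0}2^{i\veps_1q_c}\kappa_i^\veps .
$$
The series converges if $\veps_1$ is small. Since $F\lesssim H_1$, this proves \eqref{Lqc}.

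The sum over $\theta$ in Proposition \ref{prop:broad} will be controlled by the following lemma.

\begin{lemma}\label{lem:tree}
Let $\beta>0$ and $\|f\|=1$, and put $\mu(E)=\|1_E(D)f\|^2$.
\begin{enumerate}
\item[(a)] Fix $C,C'\ge1$. Then
$$
\sum\min(\mu(CQ),\mu(C\bar Q))^{1+\beta}\lesssim1,
$$
where the sum is over all $r\in2^{\mathbb Z}$ and all dyadic cubes $Q,\bar Q$ of side $r$ with $2dr\le\dist(CQ,C\bar Q)\le C'r$.
\item[(b)] Let $\|\nabla h\|_\infty\le1$ and $h_j=2^j(S_{2^j}-S_{2^{j-1}})h$. Then
$$
\sum_j\ \sum_{Q\text{ dyadic of side }2^j}\|1_Q(D)(h_jf)\|^{2+2\beta}\lesssim1 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to bound finite partial sums. Recall that there are finitely many shifted dyadic grids such that any cube lies in a cube of comparable size from one of them.

(a) Consider a term whose minimum exceeds $s$. Choose a grid cube of side $\approx r$ containing $CQ\cup C\bar Q$. It has two distinct descendants of side $r$ with mass at least $cs$, one meeting $CQ$ and one meeting $C\bar Q$. Their smallest common ancestor has side $\approx r$, and has two children of mass at least $cs$. It is thus a branch point in the tree of grid cubes of mass at least $cs$. A finite tree has fewer branch points than leaves, and here the leaves are disjoint cubes. So there are $O(1/s)$ branch points, and each accounts for $O(1)$ terms. Integrating against $s^\beta ds$ over $(0,1)$ proves (a).

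(b) Let $\tilde\chi_Q$ be a bump function equal to one on $5Q$, supported in a grid cube $Q^*$ of comparable size. Then
$$
\|1_Q(D)(h_jf)\|^2\le e_Q:=\|h_j\tilde\chi_Q(D)f\|^2\lesssim\mu(Q^*).
$$
Fix a grid and $s>0$, and consider the $Q$ with $s<\mu(Q^*)\le2s$. The cubes $Q^*$ inside a given maximal one $Q_0^*$ are nested, since two disjoint ones would have total mass greater than $2s$. So they come from $O(1)$ cubes $Q$ of each size. For these,
$$
|\tilde\chi_Q(D)f|\lesssim\omega_{2^j}*|f_0|,\qquad f_0=1_{Q_0^*}(D)f.
$$
Since $\nabla h$ is bounded, $\sum_j|h_j(x)|^2dx\,\delta_{2^{-j}}$ is a Carleson measure. Carleson's inequality and the maximal theorem \cite[Chapters II and IV]{St} give
$$
\sum_j\int|h_j|^2(\omega_{2^j}*|f_0|)^2dx\lesssim\|f_0\|^2=\mu(Q_0^*).
$$
The maximal cubes are disjoint. So this class of cubes has $\sum e_Q\lesssim1$, and hence $\sum e_Q^{1+\beta}\lesssim s^\beta$. Now sum over dyadic $s\le1$.
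\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:broad}]
Take $R\approx\kappa^{-\gamma/(10d)}$ in \S\ref{sec:trans}, the same value for all $\theta$. With $c_1$ a small constant, put
$$
\phi_1=c_1\kappa^{2/d}\theta,\qquad \phi_2=K^{1/(2d)}\phi_1 .
$$
The angles $\theta_0,\phi_1,\phi_2$ are all at most $\kappa^{1/d}\theta$, while $|J|\gtrsim R^{-3/2}T_\theta$. So if $\kappa_0$ is small, then $\psi\ge\theta_0$, and $|J|$ exceeds $T_{\theta_0}$, $T_{\phi_1}$ and $T_{\phi_2}$.

At a point $(t,x)$ of the level set, choose $Q\sim\bar Q$ with $M_Qu$ and $M_{\bar Q}u$ both greater than $\kappa H_\theta$. These determine a pair $\pi$ and a cell $\Gamma$. Let $E_{\pi,\Gamma}$ be the set of points for which $\pi,\Gamma$ arise in this way. Since $N$ is large, $R^{-N/4}\ll\kappa$. By \eqref{point} and \eqref{tail}, on $E_{\pi,\Gamma}$ we have
$$
M_Qu_{\Omega_\Gamma}>\tfrac12\kappa H_\theta,\qquad M_{\bar Q}u_{\bar\Omega_\Gamma}>\tfrac12\kappa H_\theta .
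$$
In view of \eqref{nu}, only pairs with $\nu_\pi\gtrsim\kappa^2$ occur.

Given $\pi$ and $t$, there are $O(1)$ possibilities for $Q$ and $\bar Q$. So we can apply Proposition \ref{prop:lin}(b) to the function among $u_{\Omega_\Gamma},u_{\bar\Omega_\Gamma}$ whose set has the smaller measure $\nu$. This gives
$$
(\kappa H_\theta)^2|E_{\pi,\Gamma}|\lesssim|J|\,\l^{m-1}\phi^{-p}\log(1/\kappa)\,\nu_\Gamma .
$$
Here we may always take $\phi=\phi_1$, since $H_{\phi_1}=c_1^{d/2}\kappa H_\theta$ and $\nu_\Gamma\lesssim1$. If $\nu_\Gamma\le K^{-1/2}$ we may take $\phi=\phi_2$, since $H_{\phi_2}=K^{1/4}H_{\phi_1}$.

By \eqref{kakeya}, the sum of $\nu_\Gamma$ over all cells is $O(K\nu_\pi)$, and the sum over those with $\nu_\Gamma>K^{-1/2}$ is $O(K^{1/2}\nu_\pi)$. Since $|J|=|I|/K$,
$$
(\kappa H_\theta)^2\sum_\Gamma|E_{\pi,\Gamma}|\lesssim|I|\,\l^{m-1}\phi_1^{-p}\log(1/\kappa)\big(K^{-1/2}+K^{-p/(2d)}\big)\nu_\pi .
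$$
Multiply by $(\kappa H_\theta)^{q_c-2}\approx(\l\phi_1)^p$, and recall that $p>0$ and $p+m-1=1+\gamma$. For some $\veps>0$ we obtain
$$
(\kappa H_\theta)^{q_c}|\{\Br_\theta u>\kappa H_\theta\}|\lesssim\kappa^{2\veps}\l^{1+\gamma}\sum_I|I|\sum_{\nu_\pi\gtrsim\kappa^2}\nu_\pi .
$$
Since $\nu_\pi\lesssim\kappa^{-2\beta}\nu_\pi^{1+\beta}$ and $R^d\lesssim\kappa^{-1}$, it suffices to prove, with $\beta=\veps/3$, that
\begin{equation}\label{budget}
\sum_\theta\sum_I|I|\sum_{\nu_\pi\gtrsim\kappa^2}\nu_\pi^{1+\beta}\lesssim R^{d\beta}.
\end{equation}

Let $B_t$ be a ball about $z(t)$ of radius $C_2R$ which contains the $R$-neighborhood of $\Phi_{t,t_I}B$, and define $\bar B_t$ likewise. Put $g_t(B)=\|1_{B_t}W(T_\psi G_\psi(t))\|^2$. Since $D_t\tilde u=\tilde G$, we may replace $\tilde u(t_I)$ by $\tilde u(t)$ in the definition of $\nu$ at the cost of a constant. By \eqref{weighted}, for every $t\in I$,
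$$
\nu(B)\lesssim\|1_{B_t}Wu(t)\|^2+\frac1{|I|}\int_Ig_s(B)\,ds+R^{-2N}.
$$
The same holds for $\bar B$. When $\nu_\pi\gtrsim\kappa^2$, the term $R^{-2N}$ can be absorbed. Averaging in $t$ and using Jensen's inequality,
$$
|I|\nu_\pi^{1+\beta}\lesssim\int_I\Big(\min\big(\|1_{B_t}Wu\|,\|1_{\bar B_t}Wu\|\big)^{2+2\beta}+g_t(B)^{1+\beta}+g_t(\bar B)^{1+\beta}\Big)dt .
$$

For fixed $t$, sort the pairs according to the dyadic cubes $Q\ni\xi_z(t)$ and $\bar Q\ni\xi_{\bar z}(t)$ of side $\l\theta$. The balls $B_t$ have bounded overlap. On those belonging to $Q$, the transform $Wf$ depends only on $1_{C_3Q}(D)f$, where $C_3$ is a dimensional constant. So the sum of the integrands over $\pi$ is dominated by
$$
\sum_{Q,\bar Q}\min\big(\|1_{C_3Q}(D)u\|,\|1_{C_3\bar Q}(D)u\|\big)^{2+2\beta}+\sum_Q\|1_{C_3Q}(D)T_\psi G_\psi\|^{2+2\beta}.
$$
By \eqref{transv} with $A\gg C_3$, the cubes $Q,\bar Q$ in the first sum are separated as in Lemma \ref{lem:tree}(a). The total of these sums over all $\theta$ is therefore $O(1)$.

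By H\"older's inequality, the second sum is dominated by $R^{d\beta}$ times the corresponding sum over cubes of side $\l\psi$. So \eqref{budget} follows if, for each $t$,
\begin{equation}\label{scatter}
\sum_{\psi\text{ dyadic}}\ \sum_{Q\text{ of side }\l\psi}\|1_Q(D)T_\psi G_\psi(t)\|^{2+2\beta}\lesssim1 .
\end{equation}
If $\alpha>0$, this is immediate from \eqref{trunc}, which makes the sum in $\psi$ geometric.

If $\alpha=0$, then $T_\psi=\psi$. Write $\l\psi=2^j$ and $b_j=2^j(S_{2^j}-S_{2^{j-1}})b$. Then
$$
T_\psi G_\psi=-\sum_{i\ge1}2^{-i}\,b_{j+i}^w(t,x,D/\l)u .
$$
Use Minkowski's inequality in $i$. For fixed $i$, merging the cubes of side $2^j$ into cubes of side $2^{j+i}$ can only increase the sum. By \eqref{weyl} and Minkowski's inequality in $y$, we may then replace $b_{j+i}^wu$ by $h_{j+i}f$. Here $f$ is a translate of $u(t)$, and $h$ is a translate of $\check b(t,\cdot,y)$, whose Lipschitz norm decays rapidly in $y$. Now Lemma \ref{lem:tree}(b) gives \eqref{scatter}.
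\end{proof}

\section{Submanifolds of higher codimension}\label{sec:high}

Two $L^2$ estimates remain: \eqref{L2} for $m=2$, and \eqref{goal} with $q=2$ for $m\ge3$.

\subsection*{Codimension two}
Proposition \ref{prop:lin}(a) gives \eqref{L2} up to a logarithm. To remove it, we apply Lemma \ref{lem:broad} in the normal variables only.

Let $W'$ be the transform $W$ in the variables $x'$. It is an isometry on $L^2(\Sigma)$, and the tangential factor of $\chi_0(D/\l)$ is bounded on $L^2(\Sigma)$. For each $z'=(x',\xi')$, apply Lemma \ref{lem:broad} in $\RR^2$ to $x''\mapsto W'u(t)(z',x'')$ at $x''=0$. Let $F_\theta(t)$ be the $L^2(dz')$ norm of the resulting term $\Br_\theta$.

Replacing suprema by square sums, we see that $F_\theta\lesssim\l\theta$ and that the term $\Na$ has norm $O(\l\theta_0)$. So it suffices to show, for some $\veps>0$ and all large $\theta/\theta_0$, that
\begin{equation}\label{codim2}
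\int_0^1F_\theta^2\,dt\lesssim(\theta_0/\theta)^\veps(\l\theta_0)^2 .
\end{equation}

Take $R\approx(\theta/\theta_0)^{\gamma/10}$ in \S\ref{sec:trans}, and put $\phi=K^{1/8}\theta_0$. Then $T_\phi\le|J|$. Tile the tangential phase space by boxes $\mathfrak b$, each the product of a cube of side $R$ centered at a point $x'$ with a dyadic cube $Q_1$ of side $\l\theta$. For a dyadic square $Q_2$ of side $\l\theta$, define the seminorm
$$
[f]_{\mathfrak b,Q_2}=\big\|M_{Q_2}\big(W'f(z',\cdot)\big)(0)\big\|_{L^2(z'\in\mathfrak b)} .
$$
Then
$$
F_\theta(t)^2\le\sum_{\mathfrak b}\sum_{Q_2\sim\bar Q_2}\min\big([u(t)]_{\mathfrak b,Q_2},[u(t)]_{\mathfrak b,\bar Q_2}\big)^2 .
$$

Each term determines a pair $\pi$, through $x=(x',0)$, $Q=Q_1\times Q_2$ and $\bar Q=Q_1\times\bar Q_2$. At a given time, each $\pi$ arises from $O(1)$ terms. The vector $e$ is normal to $\Sigma$, so $\{t\}\times\Sigma$ lies in a single cell $\Gamma$ of $\pi$. Let $E_\Gamma\subset J$ be the set of times at which this cell is $\Gamma$. For fixed $\pi$ these sets are disjoint.

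By \eqref{point} in $\RR^2$, integrated over $z'\in\mathfrak b$, we have $[f]_{\mathfrak b,Q_2}\lesssim\l\theta\|Wf\|_Y$ with $Y$ as in Lemma \ref{lem:cells}. Hence \eqref{tail} allows us to replace $u$ by $u_{\Omega_\Gamma}$ and $u_{\bar\Omega_\Gamma}$ in the two entries of the minimum. The total error in $F_\theta^2$ is $O((\l\theta)^2R^{-N/2})$, which is acceptable since $N$ is large. On the other hand, Minkowski's inequality gives
$$
[f]_{\mathfrak b,Q_2}\le\int\|\chi_{Q_2}(D'')f\|_{L^2(\Sigma-y'')}\,\omega_{\l\theta}(y'')\,dy''.
$$
We can thus apply Proposition \ref{prop:lin}(a), in which now $p=\gamma$. The main term of $\int_IF_\theta^2$ is dominated by
$$
\sum_\pi\sum_\Gamma\Big(|J|\,\l\phi^{-\gamma}\log(\theta/\theta_0)+(\l\phi)^2|E_\Gamma|\Big)\nu_\Gamma .
$$
By \eqref{kakeya}, $\sum_\Gamma|J|\nu_\Gamma\lesssim|I|\nu_\pi$. Since $\sum_\Gamma|E_\Gamma|^2\le|I||J|$, Cauchy-Schwarz and \eqref{kakeya} give
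$$
\sum_\Gamma|E_\Gamma|\nu_\Gamma\lesssim|I|K^{-1/2}(\nu(B)+\nu(\bar B)).
$$
Finally, $\sum_\pi(\nu(B)+\nu(\bar B))\lesssim1$ and $\l\theta_0^{-\gamma}=(\l\theta_0)^2$. So the main term is at most a multiple of
$$
|I|(\l\theta_0)^2\big(K^{-\gamma/8}\log(\theta/\theta_0)+K^{-1/4}\big).
$$
Summing over $I$ proves \eqref{codim2}, and completes the proof of Theorem \ref{thm:model}.

\subsection*{Codimension three and higher}
We return to $\RR^n$ and to the compactly supported function $w$ in \eqref{quasi}, which we may take to be real. Only the Lipschitz regularity of $\g$ is used. Let $y$ denote the last three coordinates, shifted by an arbitrary constant. We claim that
\begin{equation}\label{morawetz}
\int_{|y|\le1/\l}w^2\lesssim\l^{-1}.
\end{equation}
Granting this, the same bound holds over the $\l^{-1}$-neighborhood of any translate of $P$. Cauchy-Schwarz then gives $\|\omega_\l*|w|\|_{L^2(P_0)}^2\lesssim\l^{m-1}$, which is \eqref{goal} for $q=2$.

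Let Greek indices refer to the $y$ variables, and let $\g_0$ be $\g$ evaluated at $y=0$. Let $(h_{\mu\nu})$ be the inverse of the $3\times3$ matrix $(\g_0^{\mu\nu})$. Define
$$
\varrho=(\l^{-2}+h_{\mu\nu}y^\mu y^\nu)^{1/2},\qquad Z=\g^{l\nu}\varrho_\nu\prtl_l,\qquad
\beta=\tfrac12\g_0^{\mu\nu}\varrho_{\mu\nu}=\varrho^{-1}+\tfrac12\l^{-2}\varrho^{-3},
$$
where Greek subscripts on $\varrho$ and $\beta$ denote derivatives. Then $|Z|\lesssim1$, $\beta\lesssim\l$ and $|\varrho_{\mu\nu}|\lesssim\varrho^{-1}$. A derivative in one of the other $n-3$ variables does not worsen the natural bounds $1$, $\varrho^{-1}$, $\varrho^{-2}$ on $Z$, $\beta$, $\beta_\mu$. Since $\g-\g_0=O(\varrho)$, we have $\operatorname{div}Z=2\beta+O(1)$.

By \eqref{quasi}, the function $F=\prtl_i(\g^{ij}\prtl_jw)+\l^2w$ has norm $O(\l)$. Integration by parts gives
\begin{multline*}
-\int F\,(Zw+\beta w)=\int\g^{ij}\prtl_jw\,\prtl_iZ^l\,\prtl_lw+\int w\,\g^{ij}\prtl_jw\,\prtl_i\beta\\
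+\int\big(\beta-\tfrac12\operatorname{div}Z\big)\big(\g^{ij}\prtl_iw\,\prtl_jw-\l^2w^2\big)-\frac12\int(Z\g^{ij})\prtl_iw\,\prtl_jw .
\end{multline*}
The left side and the last two integrals are $O(\l^2)$. Up to $O(\l^2)$, the first integral on the right equals
$$
\int\varrho_{\mu\nu}(\g^{\mu j}\prtl_jw)(\g^{\nu l}\prtl_lw),
$$
which is nonnegative because $\varrho$ is convex in $y$.

In the second integral, we may discard the terms where $i$ is not a $y$ index and then replace $\g$ by $\g_0$. The cost is $\int\varrho^{-1}|w||\nabla w|\lesssim\l^2$. We then integrate by parts. The terms where $j$ is not a $y$ index are $O(\int\varrho^{-2}w^2)=O(\l^2)$. What remains is
$$
-\frac12\int w^2\,\g_0^{\mu\nu}\beta_{\mu\nu}=\frac{15}4\int\l^{-4}\varrho^{-7}w^2 ,
$$
by the identity $\Delta^2(s^2+|y|^2)^{1/2}=-15s^4(s^2+|y|^2)^{-7/2}$ in $\RR^3$. This last integral is therefore $O(\l^2)$. Since $\l^{-4}\varrho^{-7}\approx\l^3$ for $|y|\le1/\l$, we obtain \eqref{morawetz}. This completes the proof of Theorem \ref{thm:main}.

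\end{document}
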